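# The coherent Satake category is a monoidal cluster categorification in every type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Cautis and Williams that the equivariant perverse coherent sheaves on the affine Grassmannian of any simple group form a monoidal categorification of the quantum cluster algebra of the $Q$-system. The Grothendieck ring equals both the quantum cluster algebra and the upper quantum cluster algebra, over the integral coefficient ring. Every quantum cluster monomial is the class of a coherent IC sheaf. The conjecture was known in type $A$. Our proof is uniform and includes the non-simply-laced and exceptional types.

## 1. Introduction

Arinkin and Bezrukavnikov [AB] constructed the perverse coherent $t$-structure and classified its simple objects, the coherent IC sheaves. Their last example is the affine Grassmannian. There the heart is closed under convolution [BFM], and is called the coherent Satake category. It is neither semisimple nor braided, and the classification says little about how its simple objects multiply. Cautis and Williams conjectured that this multiplication is governed by a cluster algebra [CW, Conjecture 1.10]. We prove their conjecture.

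### 1.1. The result

Let $G$ be a simply connected semisimple complex group, with maximal torus $T$, Weyl group $W$, weight lattice $P$ and coweight lattice $P^\vee$. For $a\in I$, let $\alpha_a,\alpha_a^\vee,\omega_a,\omega_a^\vee$ be the simple roots and coroots and the fundamental weights and coweights. Put $C_{ab}=\langle\alpha_a^\vee,\alpha_b\rangle$. Fix a positive multiple $N$ of $4|Z(G)|$ and let $R=\mathbb Z[q^{\pm1/N}]$.

Let $\mathrm{Gr}$ be the affine Grassmannian of the adjoint group. Let $\mathcal P$ be the category of $G[[t]]\rtimes\mathbb G_m$-equivariant perverse coherent sheaves on $\mathrm{Gr}$, where $\mathbb G_m$ is the $N$-fold cover of loop rotation. Its Grothendieck ring $K$ is an $R$-algebra. It has a basis of classes of simple objects $\mathcal P_{\lambda,\mu}$, indexed by $(P^\vee\times P)/W$ and normalized in §2.1. Put
$$Q_{a,k}=[\mathcal P_{\omega_a^\vee,\,k\omega_a}]\qquad(a\in I,\ k\in\mathbb Z).$$
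A simple object is *real* if its convolution square is simple. Two elements *$q$-commute* if they commute up to a power of $q$.

**Theorem 1.** *The classes $Q_{a,0},Q_{a,1}$ $(a\in I)$ form a quantum seed with exchange matrix*
$$B=\begin{pmatrix}C^{\mathsf T}-C&-C^{\mathsf T}\\ C&0\end{pmatrix}.$$
*Let $A$ and $U$ be its quantum cluster algebra and upper quantum cluster algebra over $R$. Then:*

1. *$K=A=U$.*
2. *Every quantum cluster monomial is one of the classes $[\mathcal P_{\lambda,\mu}]$. In particular, it is the class of a real simple object.*
3. *Suppose a mutation exchanges the simple objects $M,M'$, and let $Z,Z'$ be the simple objects given by the two terms of the exchange relation. For a suitable ordering of $Z,Z'$ there are, up to grading shifts, exact sequences*
$$0\to Z\to M*M'\to Z'\to0,\qquad 0\to Z'\to M'*M\to Z\to0.$$

The matrix $B$ is that of the $Q$-system cluster algebra of Kedem and Di Francesco–Kedem [Ke, DK].

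**Corollary 2.** (a) *Every $Q_{a,n}$ is a quantum cluster variable, and the quantum $Q$-system holds:*
$$q^{\langle\omega_a^\vee,\omega_a\rangle}Q_{a,n+1}Q_{a,n-1}=Q_{a,n}^2+q^{1/2}\big[\mathcal P_{2\omega_a^\vee-\alpha_a^\vee,\;n(2\omega_a-\alpha_a)}\big].\tag{1}$$
*The last class is a monomial in the $Q_{b,k}$ with $b$ adjacent to $a$, and (1) is an exchange relation.*

(b) *The class of every object of $\mathcal P$ is a Laurent polynomial in every cluster, with coefficients in $\mathbb N[q^{\pm1/N}]$.*

### 1.2. Previous results

The rank one case is implicit in [BFM]. Cautis and Williams [CW] proved the conjecture for $GL_n$, using exact sequences on minuscule convolution varieties and known generators of a quantum unipotent cell. For all reductive groups they proved rigidity and constructed renormalized $r$-matrices. We use these last two results.

Dumanski [Du] constructed exact sequences of the form (1) in simply-laced types, without loop rotation, using Kirillov–Reshetikhin modules. He left their interpretation as cluster relations conjectural.

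Other progress concerns general linear groups and their products. Finkelberg and Fujita [FF] identified the simple classes for $GL_n$ with a dual canonical basis. Cautis and Vasserot [CV] extended this to gauge theories of finite type quivers. Schrader and Shapiro [SS] found cluster structures on quiver Coulomb branches, and Liu [Li] categorified them for certain star-shaped quivers.

To our knowledge, Theorem 1 is new in every type other than $A$. We do not address whether the remaining simple classes form a dual canonical basis.

### 1.3. Method

We realize $K$ as a ring of $q$-difference operators. The initial cluster comes from Schubert varieties and the ideal sheaves of their Schubert divisors (§4). We prove $K=U$ by restricting operators to edges of their Newton polytopes, which reduces the question to rank one (§5). A short variant of the argument of Kang, Kashiwara, Kim and Oh [KKKO2] then shows that all cluster monomials are simple (§6).

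It remains to show that cluster variables generate $K$. We first prove that $K$ is a finitely generated $A$-module (§7). We then show that the conductor of $K$ into $A$ is the unit ideal, using induction on the rank and affine Demazure operators (§8).

## 2. Preliminaries

For $\lambda\in P^\vee$ and $\mu\in P$, write $\lambda_a=\langle\lambda,\alpha_a\rangle$, $\mu_a=\langle\alpha_a^\vee,\mu\rangle$ and $d(\lambda)=\langle\lambda,2\rho\rangle$. Stabilizers in $W$ are denoted $W_\lambda$ and $W_\mu$. The symbol $\doteq$ means equality up to a power of $q$.

### 2.1. The category

Convolution is defined by writing $\mathrm{Gr}=\mathcal G/G[[t]]$, where $\mathcal G\subset G((t^{1/N}))$ is generated by $G((t))$ and the $t^\nu$, $\nu\in P^\vee$. The root space $\mathfrak g_\alpha t^j$ has weight $q^je^\alpha$.

For dominant $\lambda$, the orbit $\mathrm{Gr}^\lambda$ of $t^\lambda$ has dimension $d(\lambda)$ and perversity $-d(\lambda)/2$. As in [BFM, CW], we use formal half-integer shifts on the odd components.

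The stabilizer of $t^\lambda$ has reductive quotient $L_\lambda\times\mathbb G_m$, where $L_\lambda\subset G$ is the centralizer of $\lambda$. Let $V_\lambda(\mu)$ be the irreducible $L_\lambda$-module of highest weight $\mu$. Let $\mathcal V$ be the equivariant bundle on $\mathrm{Gr}^\lambda$ with fibre
$$q^{\langle\lambda,\mu\rangle/2+d(\lambda)/4}\,V_\lambda(\mu)$$
at $t^\lambda$. We define $\mathcal P_{\lambda,\mu}$ as the minimal extension of $\mathcal V[d(\lambda)/2]$.

By [AB, §4], $\mathcal P$ has finite length, and these are its simple objects up to grading shift. The *constituents* of $y\in K$ are the $\mathcal P_{\lambda,\mu}$ that have nonzero coefficient in $y$.

**Remark 2.1.** The papers [BFM, CW] treat $H[[t]]$-equivariant sheaves on $\mathrm{Gr}_H$ for reductive $H$. To apply them, take $H=(G\times T)/Z(G)$. Each reduced component of $\mathrm{Gr}_H$ is a copy of a component of $\mathrm{Gr}$, and the convolution diagrams agree.

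Restriction of equivariance from $H$ to $G$ is therefore $t$-exact and preserves simplicity. On simple objects it commutes with convolution up to a grading shift, which depends only on the component of the first factor and the central character of the second. Simple objects of $\mathcal P$ with a common component and $Z(G)$-character lift to simple objects for $H$ with a common component and central character. In particular, convolution preserves $\mathcal P$ and is exact on it.

We let the shift $[1/2]$ act on classes by $\sqrt{-1}$. **Until the end of §8 we adjoin $\sqrt{-1}$ to $R$ and extend scalars everywhere, without changing notation.**

### 2.2. Difference operators and Schubert classes

Let $\mathbb F=\operatorname{Frac}R[P]$ and
$$\mathcal D=\bigoplus_{\nu\in P^\vee}\mathbb F\,\tau_\nu,\qquad \tau_\nu\tau_{\nu'}=\tau_{\nu+\nu'},\qquad \tau_\nu e^\mu=q^{\langle\nu,\mu\rangle}e^\mu\tau_\nu.$$
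This is an Ore domain, on which $W$ acts by automorphisms. The *support* of $\sum f_\nu\tau_\nu$ is the set of $\nu$ with $f_\nu\ne0$.

Localization to fixed points embeds $E=K^{T\times\mathbb G_m}(\mathrm{Gr})$ in $\mathcal D$, sending the skyscraper at $t^\nu$ to $\tau_\nu$. It identifies $K$ with $E^W$, and convolution $E\times K\to E$ with multiplication in $\mathcal D$. For these standard facts, and those recalled next, see [KK], [CG, Chapters 5 and 6] and [Ku, §8.2].

Each simple factor of $G$, with highest root $\theta$, contributes an affine node $0$. Put $e^{\alpha_0}=qe^{-\theta}$ and $s_0(y)=\tau_{-\theta^\vee}s_\theta(y)$. For every node $i$, finite or affine, the Demazure operator
$$D_i=\frac1{1-e^{\alpha_i}}\,(1-e^{\alpha_i}s_i)=\frac{1}{1-e^{\alpha_i}}+\frac{1}{1-e^{-\alpha_i}}\,s_i\tag{2}$$
preserves $E$ and commutes with right multiplication by $K$. The operator $D_{w_0}$ attached to the longest element of $W$ projects $E$ onto $K$.

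Let $S_\nu$ be the closure of the orbit of $t^\nu$ under the Iwahori subgroup of the positive Borel subgroup. Put $O_\nu=[\mathcal O_{S_\nu}]\in E$. We use the following facts.

* $S_\nu$ is normal and Cohen–Macaulay, with rational singularities.
* If $\lambda$ is dominant and $u$ is minimal in $uW_\lambda$, then $\dim S_{u\lambda}=d(\lambda)-\ell(u)$. In particular $S_\lambda=\overline{\mathrm{Gr}^\lambda}$.
* $D_iO_\nu$ is either $O_\nu$ or a class $O_{\nu'}$ with $\dim S_{\nu'}=\dim S_\nu+1$.
* Each $O_\nu$ has the form $D_{i_1}\cdots D_{i_l}(\tau_\pi)$, with $\pi=0$ if $\nu$ is in the coroot lattice.

The next identity is also known (compare [Ka]).

**Lemma 2.2.** *If $\lambda,\lambda'$ are dominant and $u$ is minimal in $uW_\lambda$, then $O_{u\lambda}O_{\lambda'}=O_{u(\lambda+\lambda')}$.*

*Proof.* The twisted product $S_{u\lambda}\tilde\times S_{\lambda'}$ has the same dimension as $S_{u(\lambda+\lambda')}$. Its image under convolution is closed, irreducible and Iwahori-stable, and contains $t^{u(\lambda+\lambda')}$. So the image is $S_{u(\lambda+\lambda')}$. Over the open Iwahori orbit the map is a connected finite étale cover of an affine space, so the map is birational. Both varieties have rational singularities, and the lemma follows. ∎

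### 2.3. Leading terms

For a linear function $h':P^\vee\to\mathbb R$, the *$h'$-degree* of a nonzero $y\in\mathcal D$ is the maximum of $h'$ on its support. Its *initial form* is the sum of the terms attaining this maximum. Initial forms are multiplicative, and they extend multiplicatively to $\operatorname{Frac}\mathcal D$. The initial form of a sum is the sum of the initial forms of the summands of top degree, provided the latter sum is nonzero.

Fix an injective linear function $h:P^\vee\to\mathbb R$ that is positive on the simple coroots. Its initial form is the *leading term* $\operatorname{lt}(y)$. Only finitely many dominant coweights have $h$ below a given bound.

For dominant $\lambda$ put
$$c_\lambda=\prod_{\alpha>0}\ \prod_{0\le j<\langle\lambda,\alpha\rangle}(1-q^{-j}e^{-\alpha})^{-1},\qquad \mathbf t_\lambda=c_\lambda\tau_\lambda.\tag{3}$$
Here $c_\lambda$ is the localization factor of $\mathrm{Gr}^\lambda$ at $t^\lambda$, and it is $W_\lambda$-invariant. We have $\mathbf t_\lambda\mathbf t_{\lambda'}=\mathbf t_{\lambda+\lambda'}$, so $\mathbf t$ extends to a homomorphism $P^\vee\to\mathcal D^\times$.

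Give $\Gamma=P^\vee\oplus P$ the form $\Omega((\lambda,\mu),(\lambda',\mu'))=\langle\lambda,\mu'\rangle-\langle\lambda',\mu\rangle$. Put $\kappa=\sqrt{-1}\,q^{1/4}$ and
$$x^{(\lambda,\mu)}=\kappa^{d(\lambda)}q^{\langle\lambda,\mu\rangle/2}e^\mu\mathbf t_\lambda .$$
These elements are linearly independent over $R$, and $x^\gamma x^{\gamma'}=q^{\Omega(\gamma,\gamma')/2}x^{\gamma+\gamma'}$.

The support of $[\mathcal P_{\lambda,\mu}]$ lies in the convex hull of $W\lambda$ and in the coset of $\lambda$ modulo the coroot lattice. Restricting to $\mathrm{Gr}^\lambda$ gives
$$\operatorname{lt}[\mathcal P_{\lambda,\mu}]=\sum_{\mu'}\dim V_\lambda(\mu)_{\mu'}\;x^{(\lambda,\mu')}.\tag{4}$$
The characters of the $V_\lambda(\mu)$ form a basis of $R[P]^{W_\lambda}$. Expanding in simple classes therefore gives the following lemma.

**Lemma 2.3.** *Let $0\ne y\in K$.*

(a) *If $\lambda$ is maximal in the support of $y$ for the dominance order, then $\lambda$ is dominant and the corresponding term of $y$ lies in $R[P]^{W_\lambda}\mathbf t_\lambda$.*

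(b) *For each constituent $\mathcal P_{\lambda,\mu}$ of $y$, the number $h(\lambda)$ is at most the $h$-degree of $y$.*

(c) *For dominant $\lambda$, every nonzero element of $R[P]^{W_\lambda}\mathbf t_\lambda$ is the leading term of an element of $K$.* ∎

### 2.4. Quantum seeds

Consider $q$-commuting elements $X_j$ whose leading terms are $x^{\gamma_j}$, where $(\gamma_j)$ is a basis of $\Gamma$. Normalize their Laurent monomials $X^\gamma$ by $\operatorname{lt}X^\gamma=x^\gamma$. These monomials are a basis of a quantum torus.

Define $b_j=\sum_i b_{ij}\gamma_i$ by $\Omega(\gamma_i,b_j)=\delta_{ij}$. If the $b_{ij}$ are integers, we obtain a quantum seed in the sense of [BZ], with $q_{BZ}^{1/2}=q^{-1/N}$ and form $-\frac N2\Omega$. Mutation replaces $X_k$ by
$$X_k'=X^{-\gamma_k+\sum_i[b_{ik}]_+\gamma_i}+X^{-\gamma_k+\sum_i[-b_{ik}]_+\gamma_i}.$$
It preserves the compatibility relation between the commutation matrix and the exchange matrix, so the former determines the latter.

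Put
$$\gamma_{a,k}=(\omega_a^\vee,k\omega_a),\qquad\beta_{a,n}=(\alpha_a^\vee,n\alpha_a),\qquad\phi_{a,n}=2\gamma_{a,n}-\beta_{a,n}.$$
Then $\operatorname{lt}Q_{a,k}=x^{\gamma_{a,k}}$ and $\Omega(\gamma_{b,k},\beta_{a,n})=\delta_{ab}(n-k)$. For a basis of the form $\{\gamma_{a,k_a},\gamma_{a,k_a+1}\}_{a\in I}$, it follows that
$$\text{the column of }\gamma_{a,k_a}\text{ is }\beta_{a,k_a+1},\qquad\text{the column of }\gamma_{a,k_a+1}\text{ is }-\beta_{a,k_a}.\tag{5}$$
When all $k_a=0$, this is the matrix $B$ of Theorem 1.

We use the following results of [BZ, §§5–7], with frozen variables always inverted.

* $A\subset U$.
* $U$ is the intersection of the torus of any one seed with the tori of the adjacent seeds.
* The coefficients of a cluster monomial in the basis $X^\gamma$ are invariant under $q^{1/N}\mapsto q^{-1/N}$.
* For an acyclic seed, $A=U$. This algebra is generated by the initial variables, their first mutations, and the inverses of the frozen variables.

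## 3. A consequence of renormalized $r$-matrices

Let $M$ be a real simple object. Say that $y\in\operatorname{Frac}\mathcal D$ has *$M$-weight* $n$ if $[M]y=q^ny[M]$. If $y\ne0$ is a finite sum of weight vectors, its decomposition into weights is unique. Let $\operatorname{Int}_M(y)\subset\mathbb R$ be the convex hull of the weights that occur. Then $\operatorname{Int}_M(yy')=\operatorname{Int}_M(y)+\operatorname{Int}_M(y')$.

**Lemma 3.1.** *Let $L$ be simple and $0\neq y\in K$.*

(a) *$M*L$ is simple if and only if $[L]$ and $[M]$ $q$-commute.*

(b) *For $n\gg0$, all constituents of $[M]^ny$ $q$-commute with $[M]$. In particular $\operatorname{Int}_M(y)$ is defined.*

(c) *If $L$ is a constituent of $y$, then $\operatorname{Int}_M([L])\subset\operatorname{Int}_M(y)$.*

(d) *Given finitely many $q$-commuting classes of real simple objects, there is a monomial $Z$ in them such that every constituent of $Zy$ $q$-commutes with each of them.*

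*Proof.* The ring $K$ is graded by connected components and $Z(G)$-characters, so for (a)–(c) we may assume that $y$ is homogeneous. By Remark 2.1 we may then lift $M$ and $y$ to the group $H$. This translates all the intervals in (c) by the same number.

The category for $H$ is rigid and has renormalized $r$-matrices [CW, Theorems 1.1 and 1.2]. Hence the results of [KKKO1, §3] and [KKKO2, §3.2 and Theorem 4.1.1] hold in it; see [CW, §4 and Theorem 5.15]. They provide integers $\Lambda(M,L)$ and $\Lambda(L,M)$, independent of grading shifts, with the following properties.

* **(R1)** The number $\mathfrak d(L)=\Lambda(M,L)+\Lambda(L,M)$ is nonnegative. If $M*L$ is simple, then $\mathfrak d(L)=0$ and $[L]$ has $M$-weight $\epsilon\Lambda(M,L)$. Here $\epsilon\ne0$ is a constant depending only on conventions.
* **(R2)** $M*L$ has a simple head and a simple socle, each occurring once up to shift. The head is, up to shift, the socle of $L*M$. Every composition factor $L'$ satisfies $\Lambda(M,L')\le\Lambda(M,L)$, with equality exactly for the head. It also satisfies $\Lambda(L',M)\le\Lambda(L,M)$, with equality exactly for the socle.
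* **(R3)** The head of $M*L$ determines $L$, and so does the socle. (By adjunction, $L$ is recovered as a socle or head after convolving with a dual of $M$.)

If $M*L$ is not simple, (R2) shows that all its composition factors have smaller $\mathfrak d$ than $L$. So $M*L$ is simple exactly when $\mathfrak d(L)=0$, and then $\mathfrak d(M*L)=0$. It follows that all constituents of $[M]^ny$ have $\mathfrak d=0$ for $n\gg0$. This proves (b).

Let $\Lambda^+(y)$ and $\Lambda^-(y)$ be the maxima of $\Lambda(M,L)$ and $\Lambda(L,M)$ over the constituents $L$ of $y$. By (R2) and (R3), the heads of the $M*L$ with $\Lambda(M,L)=\Lambda^+(y)$ cannot cancel in $[M]y$. The same holds for the socles with $\Lambda(L,M)=\Lambda^-(y)$. Thus $\Lambda^\pm([M]y)=\Lambda^\pm(y)$. Taking $n\gg0$ and using (R1), we obtain
$$\operatorname{Int}_M(y)=\operatorname{Int}_M([M]^ny)=\epsilon\cdot[-\Lambda^-(y),\Lambda^+(y)].$$
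This proves (c). It also proves (a), since $\operatorname{Int}_M([L])$ is a point exactly when $\mathfrak d(L)=0$.

For (d), apply (b) to the given classes in turn. By (c), each step preserves the $q$-commutation already achieved. ∎

## 4. The initial cluster

It is convenient to start from $\{Q_{a,-1},Q_{a,0}\}$. We reach the seed of Theorem 1 by mutations in §6.

**Lemma 4.1.** *For dominant $\lambda$ we have $[\mathcal P_{\lambda,0}]=\kappa^{d(\lambda)}O_\lambda$. If $\lambda_a>0$, then*
$$[\mathcal P_{\lambda,-\omega_a}]\doteq\kappa^{d(\lambda)}e^{-\omega_a}(O_\lambda-O_{s_a\lambda}).$$

*Proof.* Let $\mathcal F$ be an equivariant maximal Cohen–Macaulay sheaf on $S_\lambda$. Both $\mathcal F[d(\lambda)/2]$ and its Grothendieck dual are concentrated in degree $-d(\lambda)/2$. This is strictly below the perversity of every boundary orbit. So $\mathcal F[d(\lambda)/2]$ is the minimal extension of its restriction to $\mathrm{Gr}^\lambda$ [AB, Theorem 4.2]. Taking $\mathcal F=\mathcal O_{S_\lambda}$ gives the first assertion, an observation that [CW] attributes to Mirković.

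The subvariety $S_{s_a\lambda}\subset S_\lambda$ is Cohen–Macaulay of codimension one. By the depth lemma, its ideal sheaf $\mathcal I$ is maximal Cohen–Macaulay.

The orbit $\mathrm{Gr}^\lambda$ is an affine bundle over $Gt^\lambda$, and $S_{s_a\lambda}$ meets it in the preimage of the $a$-th Schubert divisor. Thus $e^{-\omega_a}\mathcal I$ restricts to the $G[[t]]\rtimes\mathbb G_m$-equivariant line bundle with fibre $e^{-\omega_a}$ at $t^\lambda$. The boundary has codimension at least two, so $e^{-\omega_a}\mathcal I$ is the direct image of this bundle and is itself equivariant. The first paragraph now applies to it. ∎

Lemmas 2.2 and 4.1 give
$$[\mathcal P_{\lambda,0}][\mathcal P_{\lambda',0}]=[\mathcal P_{\lambda+\lambda',0}],\qquad Q_{a,-1}[\mathcal P_{\lambda,0}]\doteq[\mathcal P_{\lambda+\omega_a^\vee,-\omega_a}].$$
So $\mathcal P_{\lambda,0}$ is real. Its convolution with $\mathcal P_{\omega_a^\vee,-\omega_a}$ is simple in one order. It is then simple in both orders, because $K$ becomes commutative at $q^{1/N}=1$, as localization shows. By Lemma 3.1(a), $Q_{a,-1}$ $q$-commutes with every $[\mathcal P_{\lambda,0}]$.

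Say that $y\in K$ has *charge* $\mu$ if $O_\lambda y=q^{\langle\lambda,\mu\rangle}yO_\lambda$ for all dominant $\lambda$. Suppose $[\mathcal P_{\lambda,\mu}]$ $q$-commutes with all $Q_{a,0}$. Comparing leading terms in (4) shows that $V_\lambda(\mu)$ is one-dimensional and that the charge is $\mu$. By Lemma 3.1(c), all constituents of an element of charge $\mu$ have charge $\mu$.

**Lemma 4.2.** *If $y=[\mathcal P_{\lambda,\mu}]$ has charge $\mu$, then $\lambda_a+\mu_a\ge0$ for all $a$.*

*Proof.* For $\xi\in P^\vee_{\mathbb R}$, let $\deg_\xi$ be the degree function on $\mathbb F$ that takes a Laurent polynomial to the maximum of $\xi$ on its exponents. Extend it to $\mathcal D$ by taking the maximum over the coefficients. Assume that $\xi$ is injective on $P$. The corresponding initial form $\operatorname{in}^\xi$ is multiplicative, and its values have the form $e^{\mu'}\sum r_\nu\tau_\nu$ with $r_\nu\in\operatorname{Frac}R$.

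We claim that $\operatorname{in}^\xi O_\nu$ is a single $\tau_{\nu'}$ for every such $\xi$. This property, for all $\xi$ at once, holds for $\tau_\pi$ and is preserved by each $s_i$. It is also preserved by $D_i$, because one of the two coefficients in (2) has initial form $1$ and the other has negative degree. This proves the claim.

Now take $\xi$ dominant. For dominant $\lambda'$ we have $\operatorname{in}^\xi c_{\lambda'}=1$, so $\operatorname{in}^\xi O_{\lambda'}=\tau_{\lambda'}$. The charge condition then forces $\operatorname{in}^\xi y=e^\mu\sum r_\nu\tau_\nu$. Thus every coefficient of $y$ has degree at most $\langle\xi,\mu\rangle$.

Since $y$ is $W$-invariant, its coefficient at $s_a\lambda$ is a nonzero scalar times $s_a(e^\mu c_\lambda)$. By (3), this has degree $\langle\xi,\mu\rangle-(\mu_a+\lambda_a)\langle\xi,\alpha_a\rangle$. The inequality follows. ∎

**Proposition 4.3.** *The elements $Q_{a,-1},Q_{a,0}$ $q$-commute. Their normalized monomials are exactly the classes $[\mathcal P_{\lambda,\mu}]$ with $0\le-\mu_a\le\lambda_a$ for all $a$. The quantum torus $\mathcal T$ that they generate contains $K$.*

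*Proof.* Let $Z$ be a product, in any order, in which each $Q_{a,-1}$ occurs $n_a$ times. Put $\lambda=\sum n_a\omega_a^\vee$ and $\mu=-\sum n_a\omega_a$. Then $Z$ has charge $\mu$ and $\operatorname{lt}Z\doteq x^{(\lambda,\mu)}$.

Each constituent of $Z$ has the form $\mathcal P_{\lambda',\mu}$. By Lemma 4.2, $\lambda'-\lambda$ is dominant. By Lemma 2.3(b), $h(\lambda')\le h(\lambda)$. Hence $\lambda'=\lambda$ and $Z\doteq[\mathcal P_{\lambda,\mu}]$. In particular the $Q_{a,-1}$ $q$-commute. By Lemma 3.1(a), multiplying $Z$ by any $[\mathcal P_{\lambda'',0}]$ again gives a simple class. Its label and normalization are read off from (4). This proves the first two assertions.

Let $y\in K$. By Lemma 3.1(d), after multiplying $y$ by a monomial in the $Q_{a,0}$, each of its constituents has a charge. After multiplying further by a monomial in the $Q_{a,-1}$, all these charges are antidominant. By Lemma 4.2, every constituent is now one of the monomials just found. So $y\in\mathcal T$. ∎

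From now on, $A$ and $U$ are the algebras of this seed, whose exchange matrix is given by (5) with all $k_a=-1$.

## 5. The Grothendieck ring is the upper cluster algebra

Fix $a\in I$. Let $U_a$ be the upper cluster algebra obtained by freezing all variables except $Q_{a,-1}$ and $Q_{a,0}$. By §2.4, $U=\bigcap_aU_a$.

The frozen monomials are the $X^\phi$ with $\phi$ in
$$\Gamma^a=\bigoplus_{b\ne a}(\mathbb Z\omega_b^\vee\oplus\mathbb Z\omega_b).$$
This lattice contains every $\phi_{a,n}$ and is orthogonal to every $\beta_{a,n}$. By (5), the two first mutations are, up to frozen monomials,
$$Y_+=X^{\gamma_{a,1}}+X^{\gamma_{a,1}-\beta_{a,0}},\qquad Y_-=X^{\gamma_{a,-2}}+X^{\gamma_{a,-2}-\beta_{a,-1}}.$$
With $p=\langle\omega_a^\vee,\omega_a\rangle$, they satisfy
$$q^pY_+Q_{a,-1}=Q_{a,0}^2+q^{1/2}X^{\phi_{a,0}},\qquad q^pQ_{a,0}Y_-=Q_{a,-1}^2+q^{1/2}X^{\phi_{a,-1}}.\tag{6}$$
A seed with two exchangeable variables is acyclic. So $U_a$ is generated by $Y_-,Q_{a,-1},Q_{a,0},Y_+$ and the frozen monomials.

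Choose positive reals $\varepsilon_b$ $(b\ne a)$ that are linearly independent over $\mathbb Q$. Let $\operatorname{in}_a$ be the initial form for $h_a(\nu)=\sum_{b\ne a}\varepsilon_b\langle\nu,\omega_b\rangle$. For $y\in K$, the operator $\operatorname{in}_ay$ is $s_a$-invariant and supported on a line parallel to $\alpha_a^\vee$. By §2.3,
$$\operatorname{in}_aQ_{b,k}=x^{\gamma_{b,k}}\quad(b\ne a),\qquad \bar Q_k:=\operatorname{in}_aQ_{a,k}=x^{\gamma_{a,k}}+s_a(x^{\gamma_{a,k}}).$$

Define an algebra homomorphism $\Phi_a:\mathcal T\to\operatorname{Frac}\mathcal D$ by $X^\gamma\mapsto\operatorname{in}_aX^\gamma$. It preserves the leading terms of the monomials, which are linearly independent. Hence it preserves the leading term of every element, and it is injective. Put $\mathcal R_a=\Phi_a(U_a)$.

**Lemma 5.1.** *The algebra $\mathcal R_a$ consists of $s_a$-invariant elements of $\mathcal D$. It contains $R[P]^{s_a}$, all $\bar Q_k$, and all $x^\phi$ with $\phi\in\Gamma^a$.*

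*Proof.* Put $z_1=e^{\omega_a}$, $z_2=e^{\omega_a-\alpha_a}$, $\mathbf u_1=(1-e^{-\alpha_a})\mathbf t_{\omega_a^\vee}$ and $\mathbf u_2=s_a(\mathbf u_1)$. Since $s_a$ permutes the positive roots other than $\alpha_a$, formula (3) gives
$$\mathbf u_1\mathbf u_2=\mathbf u_2\mathbf u_1=\mathbf t_{2\omega_a^\vee-\alpha_a^\vee}.$$
Also $\mathbf u_iz_j=q^{p-1+\delta_{ij}}z_j\mathbf u_i$. With $d=d(\omega_a^\vee)$ we have
$$\bar Q_k=\frac{\kappa^dq^{kp/2}}{z_1-z_2}\,\big(z_1^{k+1}\mathbf u_1-z_2^{k+1}\mathbf u_2\big).$$

In $\Pi_{k,l}=q^{(k-l)p/2}\bar Q_k\bar Q_l$, the coefficients of $\mathbf u_1^2$ and $\mathbf u_2^2$ depend only on $k+l$. The coefficient of $\mathbf u_1\mathbf u_2$ is
$$-\frac{\kappa^{2d}q^{(k+l)p-l}}{z_1-z_2}\left(\frac{z_1^{k+1}z_2^{l+1}}{qz_1-z_2}+\frac{z_2^{k+1}z_1^{l+1}}{z_1-qz_2}\right).$$
Therefore
$$\Pi_{k+1,l-1}-\Pi_{k,l}=-\kappa^{2d}q^{(k+l)p-l}\,\frac{z_1^{k+1}z_2^l-z_2^{k+1}z_1^l}{z_1-z_2}\,\mathbf u_1\mathbf u_2.\tag{7}$$
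Since $\kappa^2=-q^{1/2}$, the case $k=l=n$ reads
$$q^p\bar Q_{n+1}\bar Q_{n-1}=\bar Q_n^2+q^{1/2}x^{\phi_{a,n}}.$$

Comparison with (6) gives $\Phi_a(Y_+)=\bar Q_1$ and $\Phi_a(Y_-)=\bar Q_{-2}$. So $\mathcal R_a$ is generated by $\bar Q_{-2},\dots,\bar Q_1$ and the $x^\phi$, $\phi\in\Gamma^a$. These are $s_a$-invariant elements of $\mathcal D$.

The elements $z_1z_2$ and $\mathbf u_1\mathbf u_2$ are units of $\mathcal R_a$. So (7) with $(k,l)=(0,-1)$ shows that $z_1+z_2\in\mathcal R_a$. Together with the $e^{\pm\omega_b}$, $b\neq a$, this element generates $R[P]^{s_a}$. Finally, the identity
$$(z_1+z_2)\bar Q_k=q^{-p/2}\bar Q_{k+1}+q^{p/2}z_1z_2\bar Q_{k-1}$$
shows that all $\bar Q_k$ lie in $\mathcal R_a$. ∎

**Lemma 5.2.** *For $0\ne y\in K$ we have $\operatorname{in}_ay\in\mathcal R_a$.*

*Proof.* Let $\lambda$ be the $h$-largest point in the support of $\operatorname{in}_ay$. It is maximal in the support of $y$ for the dominance order, so Lemma 2.3(a) applies. Multiplying $y$ by $\prod_{b\ne a}Q_{b,0}$ multiplies $\operatorname{in}_ay$ by a unit of $\mathcal R_a$. So we may assume $\lambda_b>0$ for all $b\ne a$. We argue by induction on $\lambda_a$.

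If $\lambda_a=0$, then $s_a$-invariance shows that $\operatorname{in}_ay$ is supported at $\lambda$ alone. It then lies in $R[P]^{s_a}\mathbf t_\lambda\subset\mathcal R_a$.

If $\lambda_a>0$, then for every $\mu\in P$ the product $\prod_bQ_{b,\mu_b}Q_{b,0}^{\lambda_b-1}$ has leading term $\doteq x^{(\lambda,\mu)}$. Its $h_a$-degree is $h_a(\lambda)$, and its image under $\operatorname{in}_a$ lies in $\mathcal R_a$ by Lemma 5.1. Choose an $R$-linear combination $y'$ of these products with the same $\lambda$-term as $y$.

If $\operatorname{in}_ay=\operatorname{in}_ay'$, we are done. Otherwise $\operatorname{in}_a(y-y')=\operatorname{in}_ay-\operatorname{in}_ay'$, and its largest point is $\lambda-j\alpha_a^\vee$ with $j>0$. The $a$-th coordinate has decreased and the others have not. So the induction hypothesis applies to $y-y'$. ∎

**Proposition 5.3.** $K=U$.

*Proof.* Let $0\neq y\in K$. We show that $y\in U_a$. The frozen monomials are units of $U_a$, so by Lemma 3.1(d) we may assume that $y$ $q$-commutes with $Q_{b,0}$ and $Q_{b,-1}$ for all $b\ne a$.

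Expand $y$ in $\mathcal T$. The commutation relations force $\langle\lambda,\omega_b\rangle$, for each $b\neq a$, to be the same for all monomials $X^{(\lambda,\mu)}$ that occur. These monomials thus have the same $h_a$-degree. Hence $\Phi_a(y)=\operatorname{in}_ay$, which lies in $\Phi_a(U_a)$ by Lemma 5.2. Since $\Phi_a$ is injective, $y\in U_a$. This proves $K\subset U$.

Conversely, let $0\ne u\in U$. Since $u\in\mathcal T$, we have $\operatorname{lt}u=f\mathbf t_\lambda$ with $f\in R[P]$. For each $a$, this is also the leading term of the $s_a$-invariant operator $\Phi_a(u)\in\mathcal D$. Hence $\lambda_a\ge0$, and $f$ is $s_a$-invariant if $\lambda_a=0$.

Thus $\lambda$ is dominant and $f\in R[P]^{W_\lambda}$. By Lemma 2.3(c), subtracting an element of $K\subset U$ cancels the leading term of $u$. Repeating this terminates, because only finitely many dominant coweights have smaller $h$. So $u\in K$. ∎

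## 6. Cluster monomials are simple

**Proposition 6.1.** *Every quantum cluster monomial is one of the classes $[\mathcal P_{\lambda,\mu}]$.*

*Proof.* This holds for the initial seed by Proposition 4.3. Suppose it holds for a seed $(X_j)$, and let $Z$ be a monomial of the seed obtained by mutation at $k$. By Proposition 5.3, $Z\in K$, and each constituent $L$ of $Z$ has its class in the torus of the new seed.

For $j\neq k$, the variable $X_j$ is the class of a real simple object and $q$-commutes with $Z$. By Lemma 3.1(c), $[L]$ has the same $X_j$-weight as $Z$. Thus $[L]=Zg$, where $g$ lies in the new torus and commutes with all $X_j$, $j\ne k$.

The commutation form is nondegenerate, so $g\in R[y^{\pm1}]$, where $y$ is the monomial whose exponent is the primitive vector along the $k$-th column of the exchange matrix. The monomial $y$ involves only the $X_j$ with $j\neq k$. By compatibility, it has nonzero $X_k$-weight.

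Apply Lemma 3.1(c) to the real simple object $M$ with class $X_k$:
$$\operatorname{Int}_M(Z)+\operatorname{Int}_M(g)=\operatorname{Int}_M([L])\subset\operatorname{Int}_M(Z).$$
So $\operatorname{Int}_M(g)=\{0\}$, which means $g\in R$. It follows that $Z=c[L]$ for a unit $c\in R$.

For large $n$, the exchange relation writes $X_k^nZ$ as an $\mathbb N[q^{\pm1/N}]$-combination of monomials of the old seed, which are simple classes. The element $X_k^n[L]$ is also such a combination of simple classes. Hence $c$ is a power of $q$. Finally, the coefficients of $\operatorname{lt}Z$ in the $x^\gamma$ are invariant under $q\mapsto q^{-1}$ by §2.4. Comparison with (4) gives $c=1$. ∎

We next identify some seeds. Let $(\,,)$ be the $W$-invariant form on $P^\vee$ with $(\theta^\vee,\theta^\vee)=2$ on each simple factor. Let $\iota:P^\vee\to P$ be the associated map. Then $\iota\omega_a^\vee=\ell_a\omega_a$ and $\iota\alpha_a^\vee=\ell_a\alpha_a$, with $\ell_a\in\{1,2,3\}$.

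Tensoring with the level one line bundle acts on $E$ by the restriction of the left $\mathbb F$-linear map
$$\sigma(\tau_\nu)=q^{(\nu,\nu)/2}e^{\iota\nu}\tau_\nu .$$
This is a $W$-equivariant ring automorphism of $\mathcal D$ that preserves $E$ and $K$. It takes simple classes to simple classes and $x^{(\lambda,\mu)}$ to $x^{(\lambda,\mu+\iota\lambda)}$. Hence $\sigma(Q_{a,k})=Q_{a,k+\ell_a}$.

**Proposition 6.2.** *The seed of Theorem 1 is mutation equivalent to the initial seed. Moreover $\sigma(A)=A$, and Corollary 2(a) holds.*

*Proof.* We follow the mutation sequence of the $Q$-system [DK]. Suppose that $\{Q_{b,k_b},Q_{b,k_b+1}\}_{b\in I}$ is a cluster, and that a real number $s$ satisfies
$$k_b\le s\ell_b\le k_b+1\quad\text{for all }b.\tag{8}$$
The exchange matrix is then given by (5). Suppose also that $s\ell_a=k_a+1=:n$. The column of $Q_{a,n-1}$ is $2\gamma_{a,n}-\phi_{a,n}$, and
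$$\phi_{a,n}=\sum_{b\ne a}|C_{ab}|\,(\omega_b^\vee,\,s\ell_b\omega_b).$$
By (8), this is a nonnegative combination of the $\gamma_{b,k_b}$ and $\gamma_{b,k_b+1}$ with $b$ adjacent to $a$. So the mutation $X'$ of $Q_{a,n-1}$ satisfies
$$q^{\langle\omega_a^\vee,\omega_a\rangle}X'Q_{a,n-1}=Q_{a,n}^2+q^{1/2}Z,$$
where $Z$ is the cluster monomial with leading term $x^{\phi_{a,n}}$. Thus $\operatorname{lt}X'=x^{\gamma_{a,n+1}}$. By Proposition 6.1, $X'=Q_{a,n+1}$ and the relation is (1). Condition (8) holds for the new cluster.

Start with all $k_b=-1$ and $s=0$. Increase $s$, performing these mutations whenever possible. After the mutations at $s=0$ we have the seed of Theorem 1. Just before $s=1$ we have $k_b=\ell_b-1$ for all $b$, which is the image of the initial seed under $\sigma$. Hence $\sigma$ permutes the seeds, and $\sigma(A)=A$. Applying powers of $\sigma$ gives (1) for all $n$. ∎

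## 7. Finiteness over the cluster algebra

**Proposition 7.1.** *$K$ is a finitely generated left $A$-module.*

*Proof.* Give $P_{\mathbb R}$ the Euclidean norm for which $\iota$ is an isometry. For $y\in\mathcal D$ put
$$\|y\|=\sup_{|\xi|=1}\deg_\xi y,$$
with $\deg_\xi$ as in the proof of Lemma 4.2. This function is $W$-invariant and satisfies
$$\|yy'\|\le\|y\|+\|y'\|,\qquad\|y+y'\|\le\max(\|y\|,\|y'\|).$$
For a Laurent polynomial it is the largest length of an exponent. For dominant $\mu$, let $m_\mu=\sum_{\mu'\in W\mu}e^{\mu'}\in K$.

For dominant $\lambda$, put $\lambda^\circ=\sum_{\lambda_a>0}\omega_a^\vee$. There are finitely many such coweights, and $W_{\lambda^\circ}=W_\lambda$. By [St], $R[P]^{W_\lambda}$ is free of finite rank over $R[P]^W$. For each $\lambda^\circ$, choose a basis $(f_j)$ and elements $y_j\in K$ with $\operatorname{lt}y_j=f_j\mathbf t_{\lambda^\circ}$. Letting $j$ run over all these choices, put
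$$K_n=\sum_j\sum_{|\mu|\le n}A\,m_\mu\,y_j .$$
Each $K_n$ is a finitely generated left $A$-submodule of $K$.

**Step 1.** *If $y\in K$, then $y\in K_{\|y\|+\mathrm{const}}$, where the constant depends only on an upper bound for the $h$-degree of $y$.*

Write $\operatorname{lt}y=\mathbf t_{\lambda-\lambda^\circ}f\,\mathbf t_{\lambda^\circ}$ with $f\in R[P]^{W_\lambda}$. Then $\|f\|\le\|y\|+\mathrm{const}$. Write $f=\sum g_jf_j$ with $g_j\in R[P]^W$.

The matrix $(w f_j)_{w\in W/W_\lambda,\,j}$ is invertible over $\mathbb F$ by Galois theory. Solving the equations $wf=\sum g_j\,wf_j$ therefore gives $\|g_j\|\le\|y\|+\mathrm{const}$.

The element $y'=\sum O_{\lambda-\lambda^\circ}\,g_j\,y_j$ has the same leading term as $y$. Since $O_{\lambda-\lambda^\circ}\in A$, it lies in $K_{\|y\|+\mathrm{const}}$. Also $\|y'\|\le\|y\|+\mathrm{const}$. Induction on the finitely many possible $\lambda$, applied to $y-y'$, completes Step 1.

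**Step 2.** *If $|\mu|$ is large, then $m_\mu y_j\in K_{|\mu|-1}$.*

Choose $a$ with $\mu_a$ maximal, so that $\mu_a$ is at least a fixed positive multiple of $|\mu|$. Put $\varpi=\omega_a^\vee$. Then $W_\mu\subset W_\varpi$. For an integer $k>0$ define
$$z=\sum_{w\in W/W_\mu}w\big(\sigma^k(\tau_{-\varpi}c_\varpi^{-1})\,e^\mu\big).$$
This operator is $W$-invariant and has coefficients in $R[P]$. So $z\in E^W=K$.

Write $O_\varpi=c_\varpi\tau_\varpi+\sum_{\nu\ne\varpi}r_\nu\tau_\nu$. Since $\sigma^k(O_\varpi)$ is $W$-invariant,
$$\sigma^k(O_\varpi)\,z=m_\mu+z',\qquad z'=\sum_{w\in W/W_\mu}\ \sum_{\nu\ne\varpi}w\big(\sigma^k(r_\nu\tau_{\nu-\varpi}c_\varpi^{-1})\,e^\mu\big).\tag{9}$$
In particular $z'\in K$. The supports of $z$ and $z'$ lie in a finite set independent of $k$ and $\mu$. Moreover
$$\|z\|,\ \|z'\|\le\max_\eta|\mu-k\,\iota\eta|+\mathrm{const},$$
with a constant independent of $k$ and $\mu$. Here $\eta$ runs over $\varpi$ and the differences $\varpi-\nu$, for $\nu\neq\varpi$ in the support of $O_\varpi$.

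Each $\eta$ is a nonnegative combination of simple coroots in which $\alpha_a^\vee$ has positive coefficient. This is clear for $\eta=\varpi$. If it failed for $\varpi-\nu$, then $(\varpi,\varpi-\nu)=0$ and so $|\nu|>|\varpi|$. That is impossible, since $\nu$ lies in the convex hull of $W\varpi$.

Hence $\langle\eta,\mu\rangle\ge\varepsilon|\mu|$ for a fixed $\varepsilon>0$, and
$$|\mu-k\,\iota\eta|\le|\mu|-k\varepsilon+\frac{k^2|\eta|^2}{2|\mu|}.$$
Choose first $k$ large and then $|\mu|$ large. Step 1 then puts $zy_j$ and $z'y_j$ in $K_{|\mu|-1}$. By Proposition 6.2, $\sigma^k(O_\varpi)\in A$. So (9) gives $m_\mu y_j\in K_{|\mu|-1}$.

By Step 1, $K=\bigcup_nK_n$. By Step 2, this union stabilizes. ∎

## 8. Cluster variables generate

We prove $A=K$ by induction on the rank, for all admissible $N$ at once. Rank zero is trivial. If $G=G_1\times G_2$, then $A$ is the tensor product of the algebras of the factors, and so is $K$ by Lemma 2.3. We may therefore assume that $G$ is simple.

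Consider the conductor
$$\mathfrak c=\{z\in K: Kz\subset A\}.$$
It is a left ideal of $K$, and $\sigma(\mathfrak c)=\mathfrak c$. We must show that $1\in\mathfrak c$.

For a set $F$ of initial variables, let $A_F\subset U_F$ be the algebras obtained by freezing $F$. The use of freezing follows Muller's method of cluster localization [Mu]. The change of coefficients in the next proof is a form of Qin's correction technique [Qi].

**Lemma 8.1.** *If $F=\{Q_{b,0}\}_{b\in I}$ or $F=\{Q_{a,-1},Q_{a,0}\}$, then $A_F=U_F$. Moreover, $\mathfrak c$ contains a power of the product $X_F$ of the elements of $F$.*

*Proof.* In the first case, (5) shows that the exchangeable part of the matrix is zero. So the seed is acyclic and $A_F=U_F$.

In the second case, let $G'$ be the simply connected group with Dynkin diagram $I\setminus\{a\}$, and denote its data by primes. The form $\Omega$ is nondegenerate on the frozen lattice $\Gamma''=\mathbb Z\omega_a^\vee\oplus\mathbb Z\omega_a$. Its orthogonal complement is spanned by the simple coroots and roots of $G'$. Orthogonal projection maps $\Gamma$ onto $\Gamma'$. For $b\ne a$, it sends $\gamma_{b,k}$ to $\gamma'_{b,k}$ and fixes $\beta_{b,n}$.

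Enlarge $N$, and enlarge $\Gamma$ to $\Gamma+\frac1m\Gamma''=\Gamma'\oplus\frac1m\Gamma''$ for a sufficiently divisible $m$. The enlarged torus is $\mathcal T'\otimes\mathcal T''$. Each exchangeable variable is a variable of $G'$ times a monomial of $\mathcal T''$, and the monomials $X^{b_j}$ are those of $G'$.

Both properties persist under mutation. The first persists because a mutated variable has the form $X^\gamma+X^{\gamma+b_k}$. The second persists because each $X^{b_j}$ commutes with the frozen variables, and so has trivial $\mathcal T''$-factor. By the induction hypothesis,
$$U_F\subset U'\otimes\mathcal T''=A'\otimes\mathcal T''=\bigoplus_\zeta A_F\,\zeta .$$
Here $\zeta$ runs over monomials $q^cX^\phi$, $\phi\in\frac1m\Gamma''$, that form a basis of the enlarged torus over $\mathcal T$ and include $1$. Intersecting with $\mathcal T$ gives $U_F=A_F$.

In both cases $K=U\subset U_F=A_F$. The cluster variables of $A_F$ lie in $A$ and $q$-commute with the elements of $F$. So each $y\in K$ satisfies $yX_F^n\in A$ for large $n$. Apply this to finitely many generators of $K$ as a left $A$-module, which exist by Proposition 7.1. We get $KX_F^n\subset A$. ∎

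**Lemma 8.2.** *$O_\lambda\in\mathfrak c$ for all but finitely many dominant $\lambda$.*

*Proof.* Let $\mathcal S$ be the commutative polynomial ring $R[Q_{b,0}:b\in I]$, and put $J=\mathfrak c\cap\mathcal S$. By Lemma 8.1, for large $n$ the ideal $J$ contains $\prod_bQ_{b,0}^n$, and $\mathfrak c$ contains $Q_{a,1}^nQ_{a,-1}^nQ_{a,0}^n$. By (1), the latter element has the form
$$Q_{a,0}^n\prod_{j=1}^n\Big(q^{u_j}Q_{a,0}^2+q^{v_j}\prod_{b\ne a}Q_{b,0}^{|C_{ab}|}\Big)\tag{10}$$
for some exponents $u_j,v_j$. So it also lies in $J$.

A prime ideal containing $J$ contains some $Q_{b,0}$. By (10), it then contains $Q_{a,0}$ for every $a$ adjacent to $b$. The Dynkin diagram is connected, so the prime contains all $Q_{a,0}$. Hence $J$ contains a power of each $Q_{a,0}$. Since $O_\lambda$ is a unit times $\prod_aQ_{a,0}^{\lambda_a}$, the lemma follows. ∎

The last argument is modelled on the description of supersingular modules of affine Hecke algebras by characters [Ol], though it uses no result from that theory.

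**Proposition 8.3.** $\mathfrak c=K$, *and therefore* $A=K$.

*Proof.* Suppose $\mathfrak c\ne K$. The subgroup $E\mathfrak c\subset E$ is stable under left multiplication by $R[P]$, under all $D_i$, and under $\sigma^{\pm1}$. These operators therefore act on $E/E\mathfrak c$. Since $D_{w_0}(E\mathfrak c)=\mathfrak c$, we have $O_0=1\notin E\mathfrak c$.

Write a coweight as $u\lambda$, with $\lambda$ dominant and $u$ minimal in $uW_\lambda$. By Lemma 2.2, $O_{u\lambda}=O_{u\lambda^\circ}O_{\lambda-\lambda^\circ}$. So Lemma 8.2 shows that all but finitely many $O_\nu$ lie in $E\mathfrak c$.

Among the others, choose $O_\nu$ with $\dim S_\nu$ maximal, and let $v\neq0$ be its image in $E/E\mathfrak c$. By maximality, for each node $i$ of the affine Dynkin diagram either $D_iv=v$ or $D_iv=0$. Put $n_i=0$ in the first case and $n_i=-1$ in the second.

Choose $\mu\in P$ and $k\in\mathbb Z$ with $\mu_a=n_a$ for $a\in I$ and $k-\langle\theta^\vee,\mu\rangle=n_0$. Let $\Theta$ be the invertible operator $y\mapsto e^\mu\sigma^k(y)$. We have $s_a\sigma=\sigma s_a$ for $a\in I$, and $s_0\sigma=e^{-\alpha_0}\sigma s_0$. It follows that $s_i\Theta=e^{-n_i\alpha_i}\Theta s_i$ for every $i$. By (2),
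$$D_i\Theta=\Theta D_i\quad\text{if }n_i=0,\qquad D_i\Theta=\Theta(1+e^{\alpha_i}D_i)\quad\text{if }n_i=-1.$$
So the nonzero vector $\Theta v$ is fixed by every $D_i$. In particular it is fixed by $D_{w_0}$, and so is represented by some $y\in K$.

Let $\lambda\ne0$ be dominant and in the coroot lattice. For each $n$ we can write $O_\lambda^n=O_{n\lambda}=D_{i_1}\cdots D_{i_l}(1)$. The $D_i$ commute with right multiplication by $K$, so
$$O_\lambda^n\,y=D_{i_1}\cdots D_{i_l}(y)\equiv y\pmod{E\mathfrak c}.$$

On the other hand, $\mathcal P_{\lambda,0}$ is real. By Lemma 3.1(b), for large $n$ the element $O_\lambda^ny$ is a sum of elements of $K$ that $q$-commute with $O_\lambda$. Hence $O_\lambda^{n+n'}y\in K\,O_\lambda^{n'}$. For large $n'$ this is contained in $\mathfrak c$, by Lemma 8.2. Thus $y\in E\mathfrak c$, which contradicts $\Theta v\ne0$. ∎

**Proof of Theorem 1 and Corollary 2.** Proposition 6.2 gives the seed and Corollary 2(a). Proposition 6.1 gives part 2 of the theorem. Propositions 5.3 and 8.3 give $K=U=A$ after adjoining $\sqrt{-1}$.

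Over the original ring $\mathbb Z[q^{\pm1/N}]$ we have $A\subset U$, and $A\subset K$ by part 2. Both inclusions become equalities after the faithfully flat extension by $\sqrt{-1}$. So they are equalities, which proves part 1.

For part 3, the exchange relation and part 2 show that $M*M'$ and $M'*M$ have length two, with factors $Z$ and $Z'$ up to shift. Lift to the group $H$ of Remark 2.1. By (R2), the head of the first convolution is the socle of the second. Restricting back to $G$ gives the two exact sequences.

Finally, let $\mathcal F\in\mathcal P$ and fix a cluster. Since $K=U$, there is a monomial $[M]$ of this cluster such that $[M][\mathcal F]$ is a polynomial in the cluster. By part 2, its coefficients are the graded Jordan–Hölder multiplicities of $M*\mathcal F$, so they lie in $\mathbb N[q^{\pm1/N}]$. This argument is due to Hernandez and Leclerc [HL], and it proves Corollary 2(b). ∎
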